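# Boltzmann Equation and Hard Sphere Gas with Heavy-Tailed Singular Data: Well-posedness, Kinetic Limit, and Stability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We remove the Gaussian velocity weight from Lanford's theorem, and from the local theory of the 3-d hard sphere Boltzmann equation with singular data. On the torus, take initial data of any size with $\int\sup_x f^0(x,v)\langle v\rangle^k\,dv<\infty$. We prove local existence for $k>2$, uniqueness and stability for $k>3$, and the short-time kinetic limit of the hard sphere gas for $k>4$. No smoothness, pointwise bound, entropy bound or lower bound is assumed. On the whole space we obtain local well-posedness in a uniformly local class with a polynomial weight.

## 1. Introduction

The hard sphere Boltzmann equation reads
$$Df=Q(f,f):=Q^+(f,f)-\nu_ff,\qquad D:=\partial_t+v\cdot\nabla_x, \tag{1.1}$$
$$Q^+(g,h)(v)=\int\big((v_*-v)\cdot\sigma\big)_+g(v')h(v_*')\,d\sigma\,dv_*,\qquad \nu_g(v)=\pi\int|v-v_*|g(v_*)\,dv_*.$$
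Here $v',v_*'$ are obtained from $v,v_*$ by exchanging their components along $\sigma\in\mathbb S^2$. Solutions are always non-negative mild solutions.

For spatially homogeneous data, finite mass and energy suffice for well-posedness [15]. In the inhomogeneous case there are global renormalized solutions [6], but solutions with bounded density are known only in narrower classes. Gualdani, Mischler and Mouhot [10] work in $L^1_vL^\infty_x(\langle v\rangle^k)$, $k>2$, in a perturbative regime. Large data with a pointwise bound $C\langle v\rangle^{-p}$, $p>6$, have unique local solutions; see [3] and [19]. The global theory of [12] assumes a weighted $L^1_vL^\infty_x$ bound on the solution. Qi [18] recently proved local well-posedness for large unbounded data in a uniformly local version of $L^1_vL^\infty_x(e^{\gamma|v|^2})$.

The derivation of (1.1) from particles goes back to Lanford [13]; see also [8, 2]. Deng, Hani and Ma [5] extended it to long times. These works assume a pointwise Gaussian bound, which Qi [18] relaxed, for short times, to a bound in $L^1_vL^\infty_x(e^{\gamma|v|^2})$. To our knowledge, every previous derivation requires Gaussian tails. We need only slightly more than four moments.

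*At the microscopic level*, we consider elastic spheres of diameter $\varepsilon$ on $\mathbb T^3$, whose dynamics is defined almost everywhere [1]. Put $\mu=\varepsilon^{-2}$. The *gas with profile $h$* has the grand canonical initial law
$$\frac1{\mathcal Z}\frac{\mu^N}{N!}\prod_{i\le N}h(x_i,v_i)\prod_{i<j}\mathbf 1_{|x_i-x_j|>\varepsilon}, \tag{1.2}$$
and its empirical measure is $\pi^\varepsilon_t(\varphi)=\mu^{-1}\sum_i\varphi(x_i(t),v_i(t))$.

### 1.1 Statement of Well-posedness Results, and Examples

Write $\langle v\rangle=(1+|v|^2)^{1/2}$, so that $|v-w|\le\langle v\rangle\langle w\rangle$. Let $L^1_l=L^1(\langle v\rangle^l\,dx\,dv)$. Sums over $R$ run over $1,2,4,\dots$

**Definition 1.1.** For a Borel function $V\ge0$ on $\mathbb R^3$, set
$$|V|_l=\int V\langle v\rangle^l\,dv,\qquad \Phi_V(r)=\sup_{P}\int_{P\cap\{\langle v\rangle\ge r\}}V,\qquad |V|_l^*=\sum_RR^l\Phi_V(R),$$
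where $P$ runs over affine planes with their area measure. For $h$ on $[0,T]\times\mathbb T^3\times\mathbb R^3$, or independent of time, set
$$\|h\|_l=\Big|\operatorname*{ess\,sup}_{t,x}|h|\Big|_l,\qquad \mathcal N_l(h)=\sup_t\|h(t)\|_{L^1_l}+\inf\big\{|U|_l+|V|^*_l:\ |h|\le U(v)+V(v)\text{ a.e.}\big\}.$$

Slicing dyadic shells by parallel planes gives $|V|_{l-1}\le C|V|^*_l$. Hence
$$c\|h\|_{l-1}\le\mathcal N_l(h)\le2\|h\|_l. \tag{1.3}$$
Thus $\mathcal N_k$ is finite on $L^1_vL^\infty_x(\langle v\rangle^k)$. It is this norm that we propagate.

**Theorem 1.2.** *Let $k>2$ and $A>0$. There are $T_*,C>0$ such that the following holds for every $f^0\ge0$ on $\mathbb T^3\times\mathbb R^3$ with $\mathcal N_k(f^0)\le A$.*

**[Existence]** *Equation (1.1) has a solution on $[0,T_*]$ with data $f^0$ and $\mathcal N_k(f)\le C$. It conserves mass, momentum and energy. If $k\ge3$, it satisfies the local conservation laws.*

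**[Uniqueness]** *If $k>3$, it is the only solution with $\mathcal N_k(f)<\infty$. For two such data, $\mathcal N_{k-1}(f_1-f_2)\le C\mathcal N_{k-1}(f_1^0-f_2^0)$.*

**[Weak Stability]** *If $k>3$ and a sequence of such data converges weakly in $L^1$, the solutions converge weakly in $L^1$ to the solution with the limit data.*

On the whole space we use the norms of [18] with a polynomial weight:
$$[h]_\delta(x,v)=\operatorname*{ess\,sup}_{|x'-x|<\delta}|h(x',v)|,\qquad \|h\|_{l,\delta}=\sup_x\big|[h]_\delta(x,\cdot)\big|_l.$$

**Theorem 1.3. [Whole Space]** *Let $k\ge19$, $0<\delta\le\infty$, and let $f^0\geq0$ on $\mathbb R^3\times\mathbb R^3$ satisfy $\|f^0\|_{k,\delta}\le A$. For some $T_*(k,\delta,A)>0$ there is a solution with $\sup_{t\le T_*}\|f(t)\|_{k-9,\delta/2}<\infty$. It satisfies the local conservation laws, and it is unique among solutions with $|f(t,x,\cdot)|_6$ bounded.*

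*Power-law tails.* If $f^0\le C\langle v\rangle^{-p}$ on the torus, we obtain existence for $p>5$, uniqueness for $p>6$, and (by Theorem 1.4) the kinetic limit for $p>7$.

*Infinitely many beams.* Take measurable sets $E_n\subset\mathbb T^3$, velocities with $|u_n|=n$, and widths $0<\rho_n\le1$. Then
$$f^0=\sum_{n\geq1}n^{-k-2}\,\mathbf 1_{E_n}(x)\,\rho_n^{-3}\mathbf 1_{|v-u_n|\le\rho_n}$$
satisfies $\|f^0\|_k\le C_k$, however small the widths are.

### 1.2 Statement of Kinetic Limit Result

**Theorem 1.4. [Kinetic Limit and Stability]** *Let $k>4$, and let $f^0,f$ be as in Theorem 1.2. After decreasing $T_*=T_*(k,A)$, there is $C=C(k,A)$ such that, for any non-negative profiles $f^0_\varepsilon\in L^1_2$, the gas with profile $f^0_\varepsilon$ satisfies*
$$\limsup_{\varepsilon\to0}\ \sup_{t\le T_*}\ \sup_{|\varphi|\le\langle v\rangle^2}\mathbb E\Big|\pi^\varepsilon_t(\varphi)-\int f(t)\varphi\,dx\,dv\Big|\le C\limsup_{\varepsilon\to0}\|f^0_\varepsilon-f^0\|_{L^1_2}.$$
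*The functions $\varphi$ need only be measurable. In particular, for $f^0_\varepsilon=f^0$ the empirical measure converges in probability to $f(t)$, and its mean density converges in $L^1_2$.*

The existence range stops just short of finite energy. We do not prove uniqueness for $k\le3$, or the kinetic limit for $k\le4$ or for long times. The exponent $19$ is not optimized. Our weak stability needs no equicontinuity in $x$, but unlike that of [18] it is not pointwise in $(t,x)$.

### 1.3 Idea of the Proof of Main Results

A particle of speed $R$ collides at a rate of order $R$. The Gaussian weight usually pays for this rate in expansions that bound gain and loss separately. We keep the loss term instead, using the fact that the same slow particles cause both the gain and the loss of fast ones.

The pointwise comparison of gain and loss for $|v|^{-p}$ gives the ratio $4/(p-2)$; see [10] and [19, Lemma 4.1]. Our majorant decays only like $|v|^{-4}$ over long ranges, so this is not a contraction. We therefore follow three consecutive collisions. Outside a small set of angles and flight lengths, they spread positions over the torus, and the supremum in $x$ is controlled by the total number of collisions. Povzner's inequality bounds that number as soon as $k>2$.

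Passing from integral to pointwise bounds by iterating Duhamel's formula is a known device near equilibrium [11, 10]. Here the background is arbitrary and may contain vacuum. Integrals over planes go back to Carleman [4], and their use for singular data is a key idea of [18].

For the particles, we introduce a truncated gas in which large collision clusters are removed. Its limit solves a coagulation equation of the kind found in [17, 2]. We control the truncation by a second moment of the cluster weight, as Norris [16] did for Smoluchowski's equation. The weight includes the energy, which explains the exponent $4$. A concentration estimate then bounds the density of possible collision partners at all points simultaneously. Particles that have left the truncated dynamics can therefore disturb the others only at a rate proportional to their own mass and energy, whatever their trajectories.

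**Constants.** $C$ and $c$ depend only on the exponents and, from Section 3 on, on $A$. The constant $C_*$ may also depend on the parameters $g^0,M$ of Section 4, but never on $\varepsilon$. Always $T\le1$.

## 2. Fast Particles in a Given Background

### 2.1 Splitting of the Gain Term

We use the identities (A.1)–(A.3) of the appendix, in which $w,v'$ are the incoming velocities. Fix $\eta\le1/8$, to be chosen small depending on $l$. Call an incoming velocity $w$ *slow* if $\langle w\rangle\le\eta|v|$. Since $|v|^2\le|w|^2+|v'|^2$, at most one incoming velocity is slow.

Let $K_gh$ be twice the part of $Q^+(g,h)$ where $w$ is slow, and $B(g,h)$ the part where neither velocity is slow. Then
$$2Q^+(g,h)=K_gh+K_hg+2B(g,h). \tag{2.1}$$
In $K_gh$ we have
$$|v|\ge8,\qquad |v'|\ge(1-\eta)|v|,\qquad |v-w|\ge(1-\eta)|v|. \tag{2.2}$$

**Lemma 2.1.** *For $l\ge2$ and non-negative functions, $|K_GU|^*_l\le C|G|_0|U|_l$, and*
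$$\mathcal N_l(B(g,h))\le C\|g\|_1\mathcal N_l(h),\qquad \mathcal N_l(K_hg)+\mathcal N_l(\nu_hg)\le C\|h\|_1\mathcal N_{l+1}(g).$$

*Proof.* By (A.3) and (2.2), $\Phi_{K_GU}(R)\le2\pi|G|_0\int_{\langle v\rangle\ge R/2}U$. Summing over $R$ gives the first bound.

Let $G,H$ be the essential suprema of $g,h$ in $(t,x)$. In $B$, both incoming brackets are at least $c\langle v\rangle$. By (A.3),
$$\Phi_{B(G,H)}(R)\le C|G|_1R^{-1}\int_{\langle v\rangle\ge cR}H,$$
so $|B(G,H)|^*_l\le C|G|_1|H|_{l-1}$. Also $|w-v'|\langle v\rangle^l\le C\langle w\rangle\langle v'\rangle^l$ in $B$, so (A.2) gives $|B(g,h)|_l\le C|g|_1|h|_l$. With (1.3), this proves the bound for $B$.

For $K_hg$, combine the first bound and (1.3) with $|K_hg|_l\le C|h|_0|g|_{l+1}$, which follows from (A.2). Finally, $\nu_h\le\pi\|h\|_1\langle v\rangle$. ∎

The rest of this section proves the following estimate. Given $g$ and $l$, put
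$$I(u)=\int_0^T\|\nu_gu\|_{L^1_l}\,dt.$$

**Proposition 2.2.** *Let $l>2$ and let $\eta=\eta(l)$ be small. Let $g,u,\Sigma\ge0$ on $[0,T]\times\mathbb T^3\times\mathbb R^3$, with $\|g\|_1\le\Gamma$ and $I(u)<\infty$. If $Du+\nu_gu\le K_gu+\Sigma$, then*
$$\mathcal N_l(u)+I(u)\le(C+C_\Gamma T)\big(\mathcal N_l(u(0))+T\mathcal N_l(\Sigma)\big).$$

After changing $g$ on a null set, we have $g\le G(v)$ everywhere, with $|G|_1\le\Gamma$. Let $\mathcal Ah$ solve $(D+\nu_g)\mathcal Ah=K_gh$ with zero data. By (A.1),
$$\mathcal Ah(t,x,v)=\int d\mathbf P(s,w)\,\frac2{\pi|v-w|^2}\int_{v+(v-w)^\perp}h(s,x-(t-s)v,\cdot), \tag{2.3}$$
where
$$d\mathbf P=e^{-\int_s^t\nu_g(s',x-(t-s')v,v)\,ds'}\,\pi|v-w|\,g(s,x-(t-s)v,w)\,\mathbf 1_{w\text{ slow}}\,dw\,ds.$$
The measure $\mathbf P$ has mass at most $1$, and its $s$-marginal has density at most $2\pi\Gamma|v|$.

### 2.2 Three Consecutive Collisions

For a non-increasing $\Phi\ge0$ with $\sum_RR^l\Phi(R)<\infty$, define
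$$W(v)=\mathbf 1_{|v|\ge1}\,|v|^{-2}\sum_R\Phi(R)\min\big\{(R/|v|)^2,(R/|v|)^{l+1}\big\}.$$
The integral of $W$ over $P\cap\{|v|\ge r\}$ is at most $2\pi\int_r^\infty W(\rho)\rho\,d\rho$. Since $l>2$, we obtain
$$|W|^*_l\le C\sum_RR^l\Phi(R),\qquad |v|^{-2}\Phi(|v|/8)\le CW(v)\quad(|v|\ge8). \tag{2.4}$$

Write the points of the plane in (2.3) as $v'=v+|v|\xi$, with $\xi\perp v-w$. By (2.2), $|v'|\ge c|v|\langle\xi\rangle$, so
$$W(v')\le C\langle\xi\rangle^{-4}W(v),\qquad\text{and hence}\qquad\mathcal AW\le CW. \tag{2.5}$$
These constants do not depend on $\eta$ or $\Gamma$.

**Lemma 2.3.** *If $\eta=\eta(l)$ is small and $0\le h\le zW$ for a constant $z$, then*
$$\mathcal A^3h(t,x,v)\le\frac z2W(v)+\mathbf 1_{|v|\ge8}\frac{C_\Gamma T}{|v|^2}\int_0^T\!\!\int_{\mathbb T^3}\int_{|v'|\ge|v|/8}(\nu_gh)(s,y,v')\,dv'\,dy\,ds.$$

*Proof.* Put $v_0=v$ and $r=|v|$. Applying (2.3) three times introduces, in this order, the variables
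$$(s_1,w_1),\ \xi_1,\ (s_2,w_2),\ \xi_2,\ (s_3,w_3),\ \xi_3,\qquad v_m=v_{m-1}+|v_{m-1}|\xi_m.$$
Set $\tau_1=s_1-s_2$, $\tau_2=s_2-s_3$, $\tau=\tau_1+\tau_2$ and $\alpha=\tau_2/\tau$. The function $h$ is evaluated at $(s_3,y,v_3)$, where
$$y=x-(t-s_1)v_0-X,\qquad X=\tau_1v_1+\tau_2v_2.$$
Define
$$n=\frac{v_0-w_1}{|v_0-w_1|},\quad q=w_2-v_1,\quad p=v_2-v_1,\quad e=n\times(q+\alpha p),\quad \Delta=e\cdot(2v_2-v_3-w_3).$$

*Step 1: Bad parameters.* For small $\theta>0$, call the parameters *good* if

1. $|\xi_1|\ge\theta$, and $|\xi_m|\le1/\theta$ for $m=1,2,3$;
2. $|v_m|\tau_m\ge\theta/(1+\Gamma)$ for $m=1,2$;
3. $|\xi_2\cdot(n\times q)|\ge\theta|n\times q|$;
4. $|\Delta|\ge\theta|e||v_2|$.

By (2.5), the bad parameters contribute at most $CzW(v)$ times their mass under the successive measures $\mathbf P$ and $\langle\xi\rangle^{-4}d\xi$. Conditions 1 and 2 fail on a set of mass $O(\theta)$. So does condition 3, because $n\times q$ lies in the plane $q^\perp$ in which $\xi_2$ varies.

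For condition 4, write $\Delta=|v_2|\,e\cdot(a-\xi_3)$, where $a=(v_2-w_3)/|v_2|$. Here $|a|\ge1/2$, $\xi_3\perp a$, and both $a$ and $e$ are fixed before $\xi_3$. If the projection of $e$ on $a^\perp$ has length at least $\sqrt\theta|e|$, failure confines $\xi_3$ to a strip of width $2\sqrt\theta$. Otherwise failure forces $|\xi_3|\ge c/\sqrt\theta$.

The bad mass is therefore $O(\sqrt\theta)$. Fix $\theta=\theta(l)$ so that the bad contribution is at most $zW/2$, and require $\eta\le\theta/8$.

*Step 2: Non-degeneracy.* For good parameters, $r/8\le|v_m|\le Cr$. We have $\xi_1\perp n$, $n\times v_0=n\times w_1$ and $|w_2|\le\eta r(1+|\xi_1|)$. Hence
$$|n\times q|\ge r\big((1-\eta)|\xi_1|-2\eta\big)\ge\theta r/2.$$
It follows that $|e|\ge\theta r/2-\alpha|v_1|/\theta$. On the other hand, $|e|$ is the distance from $q+\alpha p$ to $\mathbb Rn$. Projecting on $n\times q$ and using condition 3 gives $|e|\ge\alpha\theta|v_1|$. Together these bounds yield $|e|\ge\theta^3r/4$, and so $|\Delta|\ge cr^2$.

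*Step 3: Spreading over the torus.* Fix all variables except $v_1,v_2$, using $v_3$ in place of $\xi_3$. On good pairs $(v_1,v_2)$ consider the measure
$$d\mathfrak m=\delta\big(n\cdot(v_1-v_0)\big)\,\delta\big((w_2-v_1)\cdot(v_2-v_1)\big)\,\delta\big((w_3-v_2)\cdot(v_3-v_2)\big)\,dv_1\,dv_2.$$
Change variables to $(X,p)$. Then $dv_1dv_2=\tau^{-3}dX\,dp$, with $v_1=X/\tau-\alpha p$ and $v_2=X/\tau+(1-\alpha)p$. The gradients in $p$ of the three constraints are
$$-\alpha n,\qquad q+\alpha p,\qquad(1-\alpha)(2v_2-v_3-w_3).$$
Their determinant has modulus $\alpha(1-\alpha)|\Delta|$. For given $X$, the constraints describe a plane and two spheres in $p$, which have at most two transversal common points. Thus the image of $\mathfrak m$ under $X$ has density at most $C/(\tau\tau_1\tau_2r^2)$.

Next, $|X|\le Cr\tau$ and $X=\tau v_1+\tau_2p=\tau v_2-\tau_1p$. The velocity $v_1$ lies on a fixed plane and $v_2$ on a fixed sphere. So $X$ lies within $Cr\min(\tau_1,\tau_2)$ of a fixed plane or sphere. By condition 2, this thickness is at least $c/(1+\Gamma)$. Any translate of $\mathbb Z^3$ therefore has at most
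$$C_\Gamma(r\tau)^2\,r\min(\tau_1,\tau_2)\le C_\Gamma r^3\tau\tau_1\tau_2$$
points in this region. Consequently the image of $\mathfrak m$ under $y\in\mathbb T^3$ has density at most $C_\Gamma r$.

*Step 4: Conclusion.* In the first application of $\mathcal A$, use that $\mathbf P$ has mass at most $1$. In the other two, drop the exponentials, and in the second also use $g\le G$. By (A.1), the good contribution is at most
$$\frac C{r^2}\sup_{s_1,w_1}\int G(w_2)\,g(s_3,y,w_3)\,h(s_3,y,v_3)\,d\mathfrak m\,dv_3\,dw_3\,ds_3\,dw_2\,ds_2.$$
Apply Step 3 and $r\le8|v_2-w_3|\le8|v_3-w_3|$. The $w_3$-integral then gives $\nu_g(s_3,y,v_3)$, and the $(s_2,w_2)$-integral gives at most $T\Gamma$. ∎

### 2.3 Proof of Proposition 2.2

*Step 1: Counting collisions.* Under the uniform law on the sphere with diameter $[0,v']$, the ratio $|v|^2/|v'|^2$ is uniform on $[0,1]$. In $K_gh$ we have $|w|\le2\eta|v'|$ and $\langle v\rangle\le(1+\eta)|v|$. So (A.2) gives the Povzner inequality
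$$|K_gh|_l\le\vartheta\,|\nu_gh|_l,\qquad\vartheta=\frac4{l+2}+C\eta,$$
and $\vartheta<1$ for small $\eta$. Integrating the equation for $\mathcal Ah$ shows that $I(\mathcal Ah)$ and $\sup_t\|\mathcal Ah(t)\|_{L^1_l}$ are both at most $\vartheta I(h)$.

Let $u_0$ solve $(D+\nu_g)u_0=\Sigma$ with data $u(0)$. Put
$$u_n=\mathcal A^nu_0,\qquad\bar u=\sum_{n\ge0}u_n,\qquad A_0=\mathcal N_l(u(0))+T\mathcal N_l(\Sigma).$$
We have $u\le u_0+\mathcal Au$, and $\mathcal A^nu\to0$ because $I(u)<\infty$. Hence
$$u\le\bar u,\qquad I(\bar u)+\sup_t\|\bar u(t)\|_{L^1_l}\le CA_0.$$

*Step 2: The majorant.* After a change on a null set, $u_0\le U+V$ with $|U|_l+|V|^*_l\le2A_0$. Moreover $\mathcal AU\le V_1:=TK_GU$. Build $W$ from
$$\Phi(r)=\Phi_V(r)+\Phi_{V_1}(r)+C_\Gamma T\int_0^T\!\!\int_{\mathbb T^3}\int_{|v|\ge r}\nu_g\bar u.$$
By Lemma 2.1, Step 1 and (2.4), $|V_1|_l^*+|W|^*_l\le(C+C_\Gamma T)A_0$.

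By (2.2)–(2.4), $\mathcal A(V+V_1)\le CW$. Thus $u_1\le V_1+CW$, and $u_n\le C^nW$ for $n\ge2$. Let $z<\infty$ be the least constant with $Z_N:=u_2+\dots+u_N\le zW$. Lemma 2.3 and (2.4) give
$$Z_N\le u_2+u_3+u_4+\mathcal A^3Z_N\le(C+z/2)W.$$
So $z\le2C$ for every $N$, and $u\le U+V+V_1+CW$. ∎

## 3. Well-posedness and Stability of the Boltzmann Equation

### 3.1 Uniform Bound and Difference Estimate

**Lemma 3.1.** *Let $k>2$. There is $T_*(k,A)>0$ with the following property. Suppose $f\ge0$ has bounded velocity support, $\|f\|_0<\infty$, $\mathcal N_k(f(0))\le A$, and $Df\le Q(f,f)$ on $[0,T]$ with $T\le T_*$. Then*
$$\mathcal N_k(f)+\int_0^T\|\nu_ff\|_{L^1_k}\,dt\le C.$$

*Proof.* Apply Proposition 2.2 with $u=g=f$ and $\Sigma=B(f,f)$. By Lemma 2.1 and (1.3), the norm $N(t)=\mathcal N_k(f|_{[0,t]})$ satisfies
$$N(t)\le(C+C_{N(t)}t)\big(A+CtN(t)^2\big).$$
The function $N$ is continuous. Indeed, on the bounded velocity support, $Df$ is bounded above by a fixed integrable function of $v$. A continuity argument bounds $N$ on a time interval depending only on $k$ and $A$. Proposition 2.2 then bounds the integral. ∎

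Now let $f_1,f_2\ge0$ solve $Df_i=Q(f_i,f_i)-d_i$ with $d_i\ge0$. Put $h=|f_1-f_2|$ and $m=(f_1+f_2)/2$. Then
$$Dh+\nu_mh\le2Q^+(m,h)+\nu_hm+d_1+d_2. \tag{3.1}$$
By (A.2), $|2Q^+(m,h)|_2=|\nu_mh|_2+|\nu_hm|_2$. If $|m|_3$ is bounded, we obtain as in [15]
$$\partial_t|h|_2+\operatorname{div}_x\int v\langle v\rangle^2h\,dv\le2\pi|m|_3|h|_2+|d_1|_2+|d_2|_2. \tag{3.2}$$

### 3.2 Proof of Theorem 1.2

*Step 1: Approximation.* Consider
$$Df_n+\nu_{f_n}f_n=\mathbf 1_{|v|\le n}Q^+(f_n,f_n),\qquad f_n(0)=f_n^0:=\mathbf 1_{|v|\le n}f^0. \tag{3.3}$$
On $|v|\le n$ the quadratic terms are bounded for $\|\cdot\|_0$. Picard iteration in exponential form gives a non-negative local solution. Lemma 3.1 extends it to $[0,T_*]$ with uniform bounds.

*Step 2: Compactness.* Let $F_n=\operatorname{ess\,sup}_{t,x}f_n$ and $H_n=Q^+(F_n,F_n)$. The data are equi-integrable with bounded $k$-th moments. So $f_n^0\le L\mathbf 1_{|v|\le L}+b_n$, where $b_n\geq0$ and $\sup_n\|b_n\|_{L^1_1}\to0$ as $L\to\infty$. Since $f_n(t,x,v)\le f_n^0(x-tv,v)+H_n(v)$,
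$$Q^+(f_n,f_n)\le Q^+\big(F_n,L\mathbf 1_{|v|\le L}+H_n\big)+Q^+\big(F_n,b_n(x-tv,v)\big).$$
By (A.3), the plane integrals of $H_n$ are uniformly bounded. By (A.1), the first term is then at most $C_LF_n*|v|^{-1}$, which is bounded in $L^2_{\rm loc}$. The second term is uniformly small in $L^1$. Therefore $Q^+(f_n,f_n)$, $f_n$ and $Df_n$ are weakly relatively compact in $L^1_{\rm loc}$.

The averaging lemma [9, 6] states that, under this condition on $f_n$ and $Df_n$, the averages $\int f_n\psi\,dv$ are strongly relatively compact in $L^1_{\rm loc}(dt\,dx)$ for each $\psi\in C_c(\mathbb R^3)$. Along a subsequence, $f_n\rightharpoonup f$ in $L^1$, and $f_n(t,x,\cdot)\rightharpoonup f(t,x,\cdot)$ as measures for almost every $(t,x)$. The moments of order $k-1>1$ are uniformly bounded. By (A.2), the collision terms converge in distributions, so $f$ solves (1.1).

*Step 3: Bounds and conservation.* Choose majorants $f_n\le U_n+V_n$ with bounded norms. By Mazur's lemma and Komlós's theorem, after taking common convex combinations, $f_n\to f$ and $U_n\to U$ almost everywhere. Then $f\le U+\liminf V_n$. Fatou's lemma, applied also on each plane, gives $\mathcal N_k(f)\le C$.

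The bound on $\int\|\nu_ff\|_{L^1_k}dt$ also passes to the limit. Hence gain and loss are integrable against $\langle v\rangle^2$, and (A.2) gives the conservation laws. The energy flux is integrable when $k\ge3$.

*Step 4: Uniqueness and stability.* Let $k>3$, and let $f_1,f_2$ be solutions with finite $\mathcal N_k$. Apply Proposition 2.2 to (3.1), with
$$l=k-1,\qquad g=m,\qquad\Sigma=K_hm+2B(m,h)+\nu_hm.$$
Here $I(h)<\infty$ because $h$ is bounded in $L^1_k$. Lemma 2.1 gives $\mathcal N_l(\Sigma)\le C\mathcal N_k(m)\mathcal N_l(h)$. This term is absorbed on intervals whose length depends only on $\mathcal N_k(m)$. Iteration gives uniqueness and the Lipschitz bound.

Steps 2 and 3 apply equally to solutions whose data converge weakly in $L^1$. Uniqueness identifies their limit. ∎

### 3.3 Proof of Theorem 1.3

Take $T\le\delta/2$, and write $[h]$ for $[h(t)]_{\delta-t}$. Let $\bar v$ be a point of $\mathbb Z^3$ nearest to $v$. Since $|v-\bar v|<1$, free transport of $h(s)$ to time $t$ yields a function whose bracket is at most
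$$[h](s,x-(t-s)\bar v,v). \tag{3.4}$$
The position in (3.4) is constant on each unit cube of velocities. Summing over cubes shows that transport costs at most four moments. Picard iteration for (3.3) works in the norm $\sup_t\|\cdot\|_{0,\delta-t}$.

For $f=f_n$ put
$$N(t)=\|f(t)\|_{k-9,\delta-t},\qquad a(t)=A+\int_0^tN^2,\qquad b(t)=a(t)\int_0^tN.$$
Define $u_j$ as in Section 2.3, with $g=f$ and $\Sigma=B(f,f)$. Then $f\le\sum_ju_j$, since $\mathcal A$ restricted to bounded velocities is a bounded Volterra operator.

As $k\ge19$, (A.2) gives $|B(F,F)|_k\le C|F|_{k-9}^2$. Hence $|[u_0]|_{k-4}\le Ca$. By (3.4),
$$[u_1](t,x,v)\le V(t,x,v):=\int_0^t\big(K_{[f]}[u_0]\big)(s,x-(t-s)\bar v,v)\,ds.$$
By (A.3), the integral of $V(t,x,\cdot)$ over the part of a plane in the cube centered at $\bar v$ is at most $Cb\langle\bar v\rangle^{4-k}$. So $\Phi_{V(t,x,\cdot)}(r)\le Cb\,r^{7-k}$. This gives $|V|_{k-9}\le Cb$ and, by (2.3), $u_2\le Cb\,|v|^{5-k}\mathbf 1_{|v|\ge1}$.

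By (2.2) and (2.3),
$$\mathcal A|v|^{5-k}\le\frac{4}{(k-7)(1-\eta)^{k-5}}|v|^{5-k}\le\tfrac12|v|^{5-k}$$
for small $\eta$. Summing the series gives $N\le C(a+b)$. The right side is continuous in time, so $N\le C$ on an interval independent of $n$.

Finally, test (3.2) against $e^{-|x|/L}$, and use $|v|/L\le1+|v|^4/L^4$. When sixth moments are bounded, $y_L=\int e^{-|x|/L}|h|_2\,dx$ satisfies
$$y_L'\le Cy_L+C/L+CL^3\sup_x\big(|d_1|_2+|d_2|_2\big).$$
The defect in (3.3) has $|d_n|_2\le C/n$. Letting the indices and then $L$ tend to infinity shows that $(f_n)$ is Cauchy in $L^1_2$, locally in $x$. The limit is a solution, and it inherits the bound on $N$ by Fatou's lemma. This bound gives the local conservation laws. The same inequality with $d_i=0$ gives uniqueness. ∎

## 4. Limiting Cluster Dynamics

From now on $k>4$ and $x\in\mathbb T^3$. Truncation and mollification give smooth compactly supported functions $g^0\ge0$, arbitrarily close to $f^0$ in $L^1_2$, with $\mathcal N_k(g^0)\le CA$. Fix one, and fix $M$ larger than $\langle v\rangle^2$ on its support. The *weight* of a set of particles is $\mathcal E=\sum_i\langle v_i\rangle^2$. It is conserved by collisions within the set.

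### 4.1 Trees and Elimination of Recollisions

**Definition 4.1.** A *shape* $\mathfrak s$ with $n\geq1$ particles consists of:

- initial velocities of total weight at most $M$;
- times $0<s_1<\dots<s_{n-1}<T$ and unit vectors $\sigma_1,\dots,\sigma_{n-1}$;
- pairs $i_m<j_m$, $1\le m<n$, forming a tree on $\{1,\dots,n\}$.

At time $s_m$, particles $i_m$ and $j_m$ exchange their velocity components along $\sigma_m$. Otherwise all particles move freely on $[0,T]$. For $\varepsilon\ge0$, the conditions $x_{j_m}(s_m)=x_{i_m}(s_m)+\varepsilon\sigma_m$ determine the paths once $y=x_1(0)$ is given. We call $\lambda=(\mathfrak s,y)$ an *$\varepsilon$-tree*. It is *proper up to $t$* if no two particles come within distance $\varepsilon$ during $[0,t]$, except at the prescribed collisions.

Shapes carry the finite measure
$$d\mathfrak s=\frac1{n!}\prod_idv_i\prod_m\big((v_{i_m}-v_{j_m})(s_m^-)\cdot\sigma_m\big)_+\,ds_m\,d\sigma_m,$$
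summed over $n$ and over the pairs. Let $\mathcal S_t$ be the set of shapes with all collisions before $t$, and put $g^0(\lambda)=\prod_ig^0(x_i(0),v_i(0))$. Define a measure on trees with a marked particle by
$$\int\Psi\,d\zeta^\varepsilon_{t,x}=\int_{\mathcal S_t}\sum_ig^0(\lambda)\Psi(\lambda,i)\,d\mathfrak s,$$
where, in the $i$-th term, $\lambda$ is the $\varepsilon$-tree with $x_i(t)=x$. Its mass is at most $C_*$.

**Lemma 4.2.** *(a) For almost every shape, the $0$-tree is proper up to $T$.*

*(b) Fix $(s,x)$ and a piecewise linear path $\gamma$. For almost every shape in $\mathcal S_s$ and each $j$, the $0$-tree with $x_j(s)=x$ does not meet $\gamma$ during $[0,T]$, except possibly through particle $j$ at time $s$.*

*Proof.* We use induction on $n$. Part (a) is trivial for $n=1$.

Assume (a) for $n$ particles; we prove (b) for $n$ particles. Adding $U$ to all velocities preserves the density of $d\mathfrak s$, apart from the cutoff $M$. It moves the pinned tree by $(t-s)U$ at time $t$. The vectors $U$ that produce a meeting at some $t\ne s$ lie on countably many curves, so they form a null set. At time $s$, part (a) shows that $x_b(s)-x_j(s)$, lifted to $\mathbb R^3$, is non-zero for $b\ne j$. Rotating all velocities and all $\sigma_m$ preserves $d\mathfrak s$ and rotates this vector. It therefore avoids any given countable set almost everywhere. This proves (b).

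Now take $n+1$ particles and delete the last collision $(s,i,j,\sigma)$. By induction, the two resulting trees are almost always proper, and meet only through $i,j$ at time $s$. Restoring the collision gives $i,j$ antipodal velocities, uniformly distributed on a sphere. The velocities with which one of them later meets another particle's straight path lie on countably many lines. The particles $i,j$ meet again only if their relative velocity is parallel to a lattice vector. Both events are null on the sphere, which proves (a). ∎

### 4.2 Bound on the Mean Cluster Weight

For a bounded function $\nu\ge0$ on $[0,T]\times\mathbb T^3\times\{|v|^2\le M\}$, put
$$e_t(\lambda)=\exp\Big(-\int_0^t\sum_i\nu(s,x_i(s),v_i(s))\,ds\Big).$$
The Volterra equation
$$\nu(t,x,v)=\pi\int|v-v_i(t)|\,e_t(\lambda)\,d\zeta^0_{t,x} \tag{4.1}$$
has a unique bounded non-negative solution, by iteration. The Lipschitz constants in $x$ of the iterates satisfy $L_{n+1}(t)\le C_*+C_*\int_0^tL_n$, so $\nu$ is Lipschitz in $x$. We use this $\nu$ from now on.

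Let $g(t,x,\cdot)$ and $\chi(t,x,\cdot)$ be the images of $e_t\zeta^0_{t,x}$ and $\mathcal Ee_t\zeta^0_{t,x}$ under $v_i(t)$. They are bounded functions supported in $|v|^2\le M$, because each prescribed collision acts orthogonally on the velocities. Equation (4.1) says that $\nu=\nu_g$.

**Proposition 4.3.** *For $T\le T_*(k,A)$ we have $\|g\|_3+\|\chi\|_1\le\Lambda$, where $\Lambda$ depends only on $k,A$. Moreover $Dg=Q(g,g)-d$, with $d\ge0$ and*
$$\sup_t\|d(t)\|_{L^1_2}\le C\|g^0\|_{L^1_6}/M.$$

*Proof. Step 1: The coagulation equation.* Let $m_t=g^0(\lambda)e_t(\lambda)\,dy\,d\mathfrak s$ on $0$-trees with shape in $\mathcal S_t$. A tree whose last collision occurs at time $t$ is the merger $\lambda\star\lambda'$ of an unordered pair of trees. Such trees are created according to the measure $\frac12\mathcal K_t$, where
$$d\mathcal K_t=\big((v_i-v_j)\cdot\sigma\big)_+e_t(\lambda)e_t(\lambda')\,d\zeta^0_{t,x}(\lambda,i)\,d\zeta^0_{t,x}(\lambda',j)\,d\sigma\,dx.$$
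By (4.1), the loss due to the decay of $e_t$ is the first marginal of $\mathcal K_t$. So, for a smooth symmetric function $\Psi$ of the current phase points,
$$\frac d{dt}\int\Psi\,dm_t=\int\sum_av_a\cdot\nabla_{x_a}\Psi\,dm_t+\frac12\int\big[\Psi(\lambda\star\lambda')\mathbf 1_{\mathcal E+\mathcal E'\le M}-\Psi(\lambda)-\Psi(\lambda')\big]d\mathcal K_t. \tag{4.2}$$

*Step 2: Equations for $g$ and $\chi$.* Take $\Psi=\sum_a\varphi(x_a,v_a)$ with $\varphi\ge0$. This gives $Dg=Q(g,g)-d$, where $d\ge0$ comes from the mergers with $\mathcal E+\mathcal E'>M$. By Lemma 3.1, $\mathcal N_k(g)\le C$.

Next take $\Psi=\mathcal E\sum_a\varphi(x_a,v_a)$, and drop the indicator. The two colliding particles contribute $2Q^+(g,\chi)-\nu_g\chi$. For every other particle of $\lambda$, the factor $\mathcal E$ increases by $\mathcal E'$. The mean rate of this increase is at most $\sum_i\nu_\chi(t,x_i,v_i)\le\pi\|\chi\|_1\mathcal E$. By (2.1),
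$$D\chi+\nu_g\chi\le K_g\chi+\Sigma,\qquad\Sigma=K_\chi g+2B(g,\chi)+\pi\|\chi\|_1\chi,\qquad\chi(0)=\langle v\rangle^2g^0.$$
Apply Proposition 2.2 with $l=k-2>2$. By Lemma 2.1 and (1.3), $N=\mathcal N_{k-2}(\chi)$ satisfies $N\le C+CT(N+N^2)$. The continuity argument of Lemma 3.1 bounds $N$ for $T\le T_*(k,A)$. Now (1.3) gives the constant $\Lambda$.

*Step 3: The defect.* We have
$$\int\mathcal E^2\mathcal E'\,d\mathcal K_t\le\pi\Lambda\int\mathcal E^3\,dm_t.$$
Taking $\Psi=\mathcal E^3$ in (4.2) therefore gives $\int\mathcal E^3dm_t\le C\|g^0\|_{L^1_6}$. Since $\mathcal E'\ge1$,
$$\|d(t)\|_{L^1_2}=\frac12\int(\mathcal E+\mathcal E')\mathbf 1_{\mathcal E+\mathcal E'>M}\,d\mathcal K_t\le\frac2M\int\mathcal E^2\mathcal E'\,d\mathcal K_t\le\frac CM\|g^0\|_{L^1_6}.\qquad∎$$

## 5. Kinetic Limit and Stability of the Hard Sphere Gas

Set $T=T_*$. Throughout this section, $o(1)$ refers to $\varepsilon\to0$ with $g^0$ and $M$ fixed. Simultaneous contacts have probability zero and are ignored.

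### 5.1 The Truncated Gas and Its Concentration

Let $\tilde\omega$ be a Poisson configuration with intensity $\mu g^0$. The *truncated gas* evolves as follows.

- At time $0$, every particle within distance $\varepsilon$ of another is removed. Each remaining particle is a cluster.
- When particles of two different clusters of total weight at most $M$ touch, they collide and the clusters merge.
- At any other contact, the one or two clusters involved are removed.

A particle is *present* up to and including its removal time. Let $\tilde\pi_t$ be the empirical measure, normalized by $\mu$, of the particles not yet removed.

For an $\varepsilon$-tree $\lambda$ and $r\le\varepsilon$, let $\mathsf a^r_t(\lambda)$ be the indicator that no present particle comes within distance $r$ of a path of $\lambda$ during $[0,t]$. The tree does not act on the gas. Set $\mathsf a_t^r=1$ for $t<0$, and $p^r_t=\mathbb E\mathsf a^r_t$.

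A subset $\lambda\subset\tilde\omega$ is a surviving cluster at time $t$ exactly when two conditions hold. First, it forms by itself a tree with shape in $\mathcal S_t$, proper up to $t$. Second, $\mathsf a^\varepsilon_t(\lambda)=1$ for the gas started from $\tilde\omega\setminus\lambda$. Deleting such a cluster changes nothing else up to time $t$.

We count clusters with three tools.

**(M)** The Mecke formula [14, Chapter 4]: for a Poisson process $\Pi$ with diffuse intensity $\varrho$, and $\Psi\geq0$,
$$\mathbb E\sum_{\lambda\subset\Pi,\,|\lambda|=n}\Psi(\lambda,\Pi\setminus\lambda)=\frac1{n!}\int\mathbb E\Psi(\lambda,\Pi)\,d\varrho^{\otimes n}(\lambda).$$

**(V)** On initial data that form proper trees, $\frac1{n!}(\mu g^0)^{\otimes n}$ equals $\mu\,g^0(\lambda)\,dy\,d\mathfrak s$. Indeed, each merger replaces a relative translation of two clusters by $(s_m,\sigma_m)$, with Jacobian $\varepsilon^2((v_{i_m}-v_{j_m})\cdot\sigma_m)_+$; see [2].

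**(F)** Let $\gamma$ be a piecewise linear path. Count the times $s$, after the last collision of a tree, at which a particle $j$ of the tree enters the ball of radius $r$ around $\gamma(s)$. The change of variables $y\mapsto(s,\sigma)$ turns $\mu\,g^0(\lambda)\,dy\,d\mathfrak s$ into
$$(r/\varepsilon)^2\big((\dot\gamma(s)-v_j(s))\cdot\sigma\big)_+\,d\zeta^\varepsilon_{s,\gamma(s)+r\sigma}(\lambda,j)\,d\sigma\,ds.$$

**Lemma 5.1.** *Let $\kappa=\varepsilon^{1/6}$ and $q\ge2$. For any $t,x$, any $r\le\varepsilon$ and any deterministic $|\phi|\le1$, the variable $Z=\int\phi\,\mathsf a^r_{t-\kappa}\,d\zeta^\varepsilon_{t,x}$ satisfies*
$$\|Z-\mathbb EZ\|_{L^q}\le C_{*,q}\,\varepsilon^{1/2}.$$
*Also, $\operatorname{Var}\tilde\pi_t(\varphi)\le C_*\varepsilon^2$ whenever $|\varphi|\le\langle v\rangle^2$.*

*Proof. Step 1: Effect of added particles.* Take a Poisson configuration with intensity at most $\mu g^0$. Compare its truncated gas with the one obtained by adding a finite set $S\subset\operatorname{supp}g^0$.

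Let $\mathcal D_0$ consist of $S$ and the particles within distance $\varepsilon$ of $S$. Whenever a cluster outside $\mathcal D$ touches a present particle of $\mathcal D$ in either gas, add that cluster to $\mathcal D$. Particles outside $\mathcal D_t$ have the same history up to $t$ in both gases.

Each addition contains at most $M$ particles, and deleting the added cluster does not affect the earlier history of $\mathcal D$. Each particle of $\mathcal D$ has at most two paths, of speed at most $\sqrt M$. So (M), (V) and (F) give
$$\mathbb E|\mathcal D_t|^q\le\mathbb E|\mathcal D_0|^q+C_{*,q}\int_0^t\mathbb E|\mathcal D_s|^q\,ds.$$
Since $\mu\varepsilon^3\le1$, Gronwall's lemma yields $\mathbb E|\mathcal D_T|^q\le C_{*,q}|S|^q$.

*Step 2: Effect of one path.* Let $\gamma$ have speed at most $\sqrt M$. Suppose a tree comes within $\varepsilon$ of $\gamma$ before time $t-\kappa$. Then one of its particles is within $C_*\varepsilon$ of $\gamma(s)$ for some $s\in\varepsilon\mathbb Z\cap[0,t-\kappa]$.

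Integrate first over a common velocity shift $U$, as in Lemma 4.2. It ranges over a bounded set and moves the particle by $(s-t)U$. Each $s$ therefore contributes $\zeta^\varepsilon_{t,x}$-measure at most $C_*(\varepsilon/\kappa)^3$, and the total is at most $C_*\varepsilon^2\kappa^{-3}$.

Hence adding $S$ changes $Z$ by at most $C_*|\mathcal D_T|\varepsilon^{3/2}$. It changes $\tilde\pi_t(\varphi)$ by at most $C_*|\mathcal D_T|\varepsilon^2$.

*Step 3: Martingale estimate.* Write $\tilde\omega$ as the union of $\lceil\mu\rceil$ independent identically distributed Poisson configurations, and reveal them one at a time. Their sizes have bounded moments. By Steps 1 and 2, the martingale differences $d_j$ of $Z$ satisfy $\|d_j\|_{L^q}\le C_{*,q}\varepsilon^{3/2}$. Burkholder's inequality
$$\Big\|\sum_jd_j\Big\|_{L^q}\le C_q\Big(\sum_j\|d_j\|_{L^q}^2\Big)^{1/2}$$
proves the first claim. The second follows in the same way. ∎

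### 5.2 Limit of the Truncated Gas

Put $\varepsilon'=\varepsilon-\varepsilon^2$. For an $\varepsilon$-tree, $e_t(\lambda)$ is computed along its own paths.

**Lemma 5.2.** *Define*
$$\operatorname{Err}(t)=\int_{\mathcal S_T}\ \sup_{y\in\mathbb T^3,\ s\le t,\ r\in\{\varepsilon,\varepsilon'\}}|p^r_s(\lambda)-e_s(\lambda)|\,d\mathfrak s.$$
*Then $\operatorname{Err}(T)=o(1)$. Moreover $0\le p^r_{t-\kappa}-p^r_t\le C_*\kappa$.*

*Proof.* Fix $\lambda$, with paths $\gamma_a$. We have $p^r_0\ge1-C_*\varepsilon$. Sum over the cluster $\lambda'$ that first comes within distance $r$ of $\lambda$. By (M), (V) and (F),
$$p^r_t=p^r_0-\frac{r^2}{\varepsilon^2}\int_0^t\sum_a\int_{\mathbb S^2}\mathbb E\Big[\mathsf a^r_s(\lambda)\int\big((\dot\gamma_a-v_j)\cdot\sigma\big)_+J\,\mathsf a^\varepsilon_s(\lambda')\,d\zeta^\varepsilon_{s,\gamma_a(s)+r\sigma}(\lambda',j)\Big]d\sigma\,ds. \tag{5.1}$$
Here $J$ is the indicator that $\lambda'$ is proper up to $s$ and has not come within distance $r$ of $\lambda$ earlier. The integrand is at most $C_*$, which proves the second claim.

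We make four replacements in (5.1).

1. *Replace $J$ by $1$.* Bounding $g^0(\lambda')$ by $C_*$ bounds the error by a quantity $\rho_\varepsilon(\mathfrak s)\le C_*$ independent of $y$. By Lemma 4.2, for almost all parameters the limiting paths meet only at the prescribed contacts. Near each such contact the relative motion is linear, approaching before it and receding after a collision. Away from them the limiting distances are bounded below. So $J=1$ for small $\varepsilon$, and $\int\rho_\varepsilon\,d\mathfrak s\to0$ by dominated convergence.

2. *Replace the inner integral by its expectation.* Passing from $\mathsf a^\varepsilon_s$ to $\mathsf a^\varepsilon_{s-\kappa}$ costs $C_*\kappa$ in mean, by the second claim. Lemma 5.1 then shows that the whole replacement costs at most $C_*\kappa$.

3. *Replace $p^\varepsilon_s(\lambda')$ by $e_s(\lambda')$.* This costs $C_*\operatorname{Err}(s)$ at time $s$.

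4. *Replace $(r/\varepsilon)^2\zeta^\varepsilon_{s,\gamma_a+r\sigma}$ by $\zeta^0_{s,\gamma_a}$.* This costs $C_*\varepsilon$, since $g^0$ and $\nu$ are Lipschitz in $x$.

By (4.1), we obtain
$$\Big|p^r_t-1+\int_0^tp^r_s\sum_a\nu(s,\gamma_a,\dot\gamma_a)\,ds\Big|\le C_*\Big(\kappa+\rho_\varepsilon(\mathfrak s)+\int_0^t\operatorname{Err}\Big).$$
The function $e_t(\lambda)$ makes the left side vanish. By Gronwall's lemma, $|p^r_t-e_t|$ obeys a bound of the same form. Integrating in $\mathfrak s$ gives $\operatorname{Err}(t)\le o(1)+C_*\int_0^t\operatorname{Err}$, and a second application concludes. ∎

**Proposition 5.3.** *Uniformly in $t\le T$ and $|\varphi|\le\langle v\rangle^2$,*
$$\mathbb E\Big|\tilde\pi_t(\varphi)-\int g(t)\varphi\Big|=o(1). \tag{5.2}$$
*Moreover the variable*
$$X^*=\sup_{t\le T,\ x\in\mathbb T^3}\int\mathcal E(\lambda)\langle v_i(t)\rangle\,\mathsf a^\varepsilon_t(\lambda)\,d\zeta^\varepsilon_{t,x}$$
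*satisfies $X^*\le C_*$ and $\mathbb P(X^*>\Lambda+1)=o(1)$.*

*Proof.* By (M) and (V),
$$\mathbb E\tilde\pi_t(\varphi)=\int dx\int\mathbf 1_{\text{proper up to }t}\ \varphi(x,v_i(t))\,p^\varepsilon_t(\lambda)\,d\zeta^\varepsilon_{t,x}.$$
The arguments of $\varphi$ do not depend on $\varepsilon$. So Lemmas 4.2 and 5.2 give convergence to $\int g(t)\varphi$, uniformly in $t$ and $\varphi$. The variance bound of Lemma 5.1 proves (5.2).

The bound $X^*\le C_*$ is clear. Take a grid in $(t,x)$ of mesh $\varepsilon^3$, with $O(\varepsilon^{-12})$ points. Given $(t,x)$, choose a neighboring grid point $(t_0,x_0)$ with $t_0\le t$. The set $\mathcal S_t\setminus\mathcal S_{t_0}$ has measure at most $C_*\varepsilon^3$. For a shape in $\mathcal S_{t_0}$, the trees pinned at the two points differ by a translation of length at most $C_*\varepsilon^3\le\varepsilon^2$. So the integral at $(t,x)$ is at most
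$$\int\mathcal E\langle v_i(t_0)\rangle\,\mathsf a^{\varepsilon'}_{t_0-\kappa}\,d\zeta^\varepsilon_{t_0,x_0}+C_*\varepsilon^3.$$
By Lemma 5.2, its mean is $|\chi(t_0,x_0,\cdot)|_1+o(1)$, uniformly on the grid. This moment of $\chi$ is continuous in $(t,x)$, so it is everywhere at most $\Lambda$. Lemma 5.1 with $q=26$ bounds the probability of a deviation larger than $1/2$ by $C_*\varepsilon^{13}$. A union bound concludes. ∎

### 5.3 Coupling and Proof of Theorem 1.4

Write $h=f^0_\varepsilon$. We may assume that $\|h\|_{L^1_2}$ is bounded.

*Step 1: Coupling the initial data.* We use the birth and death construction of [7]. Let $\Pi$ be a Poisson process of points $(z,\alpha,b,\ell)$, where
$$z\in\mathbb T^3\times\mathbb R^3,\qquad0<\alpha<\max(h,g^0)(z),\qquad b\in\mathbb R,\qquad\ell>0,$$
with intensity $\mu\,dz\,d\alpha\,db\,e^{-\ell}d\ell$. A point *lives* during the interval $[b,b+\ell]$ of an auxiliary time. The points with $\alpha<g^0(z)$ living at $0$ form $\tilde\omega$.

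Examine the points with $\alpha<h(z)$ in order of birth. Accept a point unless its position is within $\varepsilon$ of a living accepted point. This is well defined, since there are arbitrarily early times at which no point lives. The living accepted points form a stationary birth and death process. The law (1.2) satisfies detailed balance for it. It is the only invariant law, since the empty configuration is reached almost surely from every state. So the accepted points living at $0$ form a configuration $\omega$ with law (1.2).

Call a point *common* if it lives at $0$, has $\alpha<\min(h,g^0)(z)$, and no other point of $\Pi$ with an overlapping life interval lies within distance $\varepsilon$. Common points belong to both $\omega$ and $\tilde\omega$. Deleting some of them from $\Pi$ changes the status of no other point.

*Step 2: Clean clusters.* Run the hard sphere dynamics from $\omega$ and the truncated dynamics from $\tilde\omega$. A set of common points is a *clean cluster* at time $t$ if it is both a surviving cluster of the truncated gas and a connected component of the true collision graph on $[0,t]$. Its particles have the same paths in both systems up to $t$. The union $\mathcal C_t$ of the clean clusters decreases in time.

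Computing weights from the initial velocities, set
$$Y_t=\mu^{-1}\big(\mathcal E(\omega\setminus\mathcal C_t)+\mathcal E(\tilde\omega\setminus\mathcal C_t)\big).$$
Neither complement has exchanged energy with $\mathcal C_t$. So the current weight of the unclean particles in the two systems is at most $\mu Y_t$. In particular,
$$|\pi^\varepsilon_t(\varphi)-\tilde\pi_t(\varphi)|\le Y_t\qquad\text{for }|\varphi|\le\langle v\rangle^2. \tag{5.3}$$

Initially, the points with $\alpha$ between $h$ and $g^0$ contribute at most $\|h-g^0\|_{L^1_2}$ to $\mathbb EY_0$. By (M), the other points that are not common contribute at most $C_*\mu\varepsilon^3\|h+g^0\|_{L^1}=o(1)$.

*Step 3: Growth of $Y$.* A clean cluster leaves $\mathcal C$ in one of two ways.

First, it may be removed from the truncated gas. By (5.2) with $\varphi=\langle v\rangle^2$ and Proposition 4.3, the expected total removed weight, divided by $\mu$, is at most $C\|g^0\|_{L^1_6}/M+o(1)$.

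Second, it may touch an unclean particle, in either system, at some time $s$. Delete the cluster $\lambda$ from $\Pi$. Before time $s$, this changes neither the paths nor the status of any other particle, and $\lambda$ avoids the remaining truncated gas.

Apply (M) to $\Pi$, using $\min(h,g^0)\le g^0$. Then apply (V), and (F) along the path of each unclean particle. Such a particle, with velocity $v$, takes clean weight at rate at most $4\pi\langle v\rangle X^*$. The sum of $\langle v\rangle$ over these particles is at most $\mu Y_s$.

Weight leaving $\mathcal C$ is counted twice in $Y$. Therefore
$$\mathbb EY_t\le\|h-g^0\|_{L^1_2}+\frac CM\|g^0\|_{L^1_6}+o(1)+8\pi\int_0^t\mathbb E[X^*Y_s]\,ds. \tag{5.4}$$

The event $\mathcal B=\{X^*>\Lambda+1\}$ depends only on $\tilde\omega$ and has probability $o(1)$. We have $Y_s\le2\mu^{-1}\mathcal E(\tilde\omega)+Y'$, where $\mu Y'$ is the weight of the points with $\alpha\ge g^0(z)$ living at $0$. The first term is bounded in $L^2(\mathbb P)$. The second has bounded mean and is independent of $\mathcal B$. Since $X^*\le C_*$,
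$$\mathbb E[X^*Y_s]\le(\Lambda+1)\mathbb EY_s+o(1).$$
Gronwall's lemma in (5.4) now gives
$$\mathbb EY_T\le C\|h-g^0\|_{L^1_2}+\frac CM\|g^0\|_{L^1_6}+o(1), \tag{5.5}$$
with $C$ independent of $g^0$ and $M$.

*Step 4: Conclusion.* Both $\|f\|_3$ and $\|g\|_3$ are bounded in terms of $k$ and $A$. By (3.2) and Proposition 4.3,
$$\sup_t\|f(t)-g(t)\|_{L^1_2}\le C\|f^0-g^0\|_{L^1_2}+\frac CM\|g^0\|_{L^1_6}.$$
Combine this with (5.2), (5.3) and (5.5). Let $\varepsilon\to0$, then $M\to\infty$, and finally $g^0\to f^0$ in $L^1_2$. This proves Theorem 1.4. ∎

## Appendix A. Geometric Identities for the Gain Term

Carleman's representation [4] states that, for non-negative Borel functions $g,h$,
$$Q^+(g,h)(v)=\iint g(w)h(v')\,\delta\big((w-v)\cdot(v'-v)\big)\,dw\,dv'=\int\frac{g(w)}{|v-w|}\Big(\int_{v+(v-w)^\perp}h\Big)dw. \tag{A.1}$$
In particular, $Q^+$ is symmetric. Let $S$ be the sphere with diameter $[w,v']$, and let $\operatorname{avg}$ denote the uniform average, taken to be $0$ on the empty set. For $\varphi\geq0$ and any plane $P$,
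$$\int Q^+(g,h)\varphi\,dv=\pi\iint g(w)h(v')\,|w-v'|\operatorname*{avg}_S\varphi\ dw\,dv', \tag{A.2}$$
$$\int_PQ^+(g,h)\varphi=\pi\iint g(w)h(v')\operatorname*{avg}_{S\cap P}\varphi\ dw\,dv'. \tag{A.3}$$
Indeed, the argument of $\delta$ in (A.1) has the form $|v-v_c|^2-\rho^2$, both on $\mathbb R^3$ and on $P$. The measure $\delta(|v-v_c|^2-\rho^2)$ is uniform, with mass $2\pi\rho$ in dimension three and $\pi$ in dimension two. These identities also appear in [18, Appendix A].
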